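\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{restate}[2][Theorem]{\begin{trivlist}
\item[\hskip\labelsep{\bfseries #1}\hskip\labelsep{\bfseries #2.}]\itshape}{\end{trivlist}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\EH}{EH}
\DeclareMathOperator{\SFH}{SFH}
\DeclareMathOperator{\Int}{int}
\def\dfn#1{{\em #1}}

\title{Pleats, ribbons and equality in the Bennequin bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study equality in the Bennequin bound for links that need not be fibered. We show that every closed tight contact $3$--manifold, including the standard $3$--sphere, contains genus one transverse knots that attain the bound and are not strongly quasipositive. This disproves a conjecture of Hayden and of Ito and Kawamuro. We then characterize the irreducible tight contact manifolds in which the weaker statement about smooth knot types is true. It holds in every tight lens space, also for rationally null-homologous links, and it fails in the standard $3$--torus.
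\end{abstract}

\maketitle

Let $L$ be a transverse link in a tight contact $3$--manifold $(M,\xi)$, and let $\Sigma$ be a rational Seifert surface of order $r$ for $L$. Baker and Etnyre \cite{BE} proved that
\[
r\, sl_\Q(L,[\Sigma])\leq -\chi(\Sigma).
\]
Call $\Sigma$ \dfn{sharp} if equality holds. Extending \cite{He, EVHM}, they also showed that a fiber is sharp exactly when $\xi$ is supported by the corresponding rational open book, possibly with Giroux torsion added \cite[Theorem 4.2]{BE}. In this paper we determine what happens when there is no fibration.

The natural substitute for a page is a \dfn{ribbon}, by which we mean a rational Seifert surface on whose interior $d\alpha$ is positive for some contact form $\alpha$. Ribbons are sharp, and when $r=1$ a transverse link bounds a ribbon if and only if it is strongly quasipositive \cite{BI, Ha}. It has been conjectured that every transverse link that attains the Bennequin bound in a tight contact manifold is strongly quasipositive, see \cite[Conjecture 4.1]{Ha} and \cite{IK}. This is known for fibered links in the absence of Giroux torsion \cite[Corollary 3]{Ha}. Very recently Iida and Suzuki \cite{IS} proved that every sharp Seifert surface in $(S^3,\xi_\std)$ is \emph{smoothly} isotopic to a ribbon. Their isotopy is not required to preserve the transverse type of the boundary. Our first result shows that in general it cannot, and that the conjecture is false in every tight contact manifold.

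\begin{restate}{\ref{thm:transverse}}
Every closed tight contact $3$--manifold contains transverse knots, in infinitely many smooth knot types, that have a sharp Seifert surface of genus one and are not strongly quasipositive.
\end{restate}

In particular, $(S^3,\xi_\std)$ contains a transverse knot with $sl=2g-1=1$ that is not transversely isotopic to the closure of a strongly quasipositive braid. The genus is as small as possible, since a sharp disk is isotopic rel boundary to a ribbon.

The difference between sharp surfaces and ribbons is accounted for by a local form of Giroux torsion. A \dfn{pleat} is a solid torus with a particular $S^1$--invariant contact structure, and it can be \dfn{flattened} in four ways by changing the contact structure in its interior, see Subsection~\ref{sec:pleats}.

\begin{restate}{\ref{thm:sharp}}
Let $\Sigma$ be a rational Seifert surface for a transverse link $L$ in $(M,\xi)$, and suppose $\xi$ is tight on $M-L$. Then $\Sigma$ is sharp if and only if it can be turned into a ribbon by finitely many isotopies rel $L$ and flattenings of pleats along $\Sigma$.
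\end{restate}

The proof is the elimination procedure of \cite{IS}, applied to rational surfaces in an arbitrary manifold, and we claim no novelty for the method. Combined with a new converse, it tells us exactly when the theorem of Iida and Suzuki extends from $S^3$ to another irreducible manifold.

\begin{restate}{\ref{thm:types}}
For a tight contact structure $\xi$ on a closed irreducible $3$--manifold the following are equivalent.
\begin{enumerate}
\item Every sharp rational Seifert surface is smoothly isotopic to a ribbon.
\item Every knot type in which the Bennequin bound is attained has a strongly quasipositive representative.
\item Every pleat has a flattening that is isotopic to $\xi$.
\end{enumerate}
\end{restate}

\begin{restate}[Corollary]{\ref{cor:examples}}
These conditions hold for all tight contact structures on lens spaces and on small Seifert fibered $L$--spaces. They fail for the Stein fillable contact structure on $T^3$.
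\end{restate}

The main tool is the three-term relation of Honda, Kazez and Mati\'c \cite{HKM2}, which writes the contact class as the sum of the classes of two flattenings. Iida and Suzuki use it to see that one of the two terms is nonzero. For Theorem~\ref{thm:transverse} we arrange that \emph{both} terms are nonzero in the complement of the Seifert surface. They then lie in different $\Spinc$ structures, which is impossible for a ribbon. Contact classes that are sums of this kind appear in \cite{GV}. We also borrow the idea of decomposing along a page from \cite{EVV}, that of using the $\Spinc$ grading of a Seifert surface complement from \cite{HJS}, and that of tying knots in bands from \cite{Al}.

\section{Ribbons and pleats}\label{sec:basics}

Throughout, $M$ is closed, connected and oriented, and contact structures are positive and cooriented. A rational Seifert surface has no closed components and wraps $r$ times around each component of its link, as in \cite[Section 6]{BE}. Deleting a thin collar leaves an embedded surface with positively transverse boundary, and we use this surface without changing notation. For convex surfaces see \cite{Ho}, and for the case of transverse boundary see \cite[Section 2]{EVHM}.

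\subsection{Ribbons}
The characteristic foliation of $\Sigma$ flows out along $\partial\Sigma$. After a small perturbation it is Morse--Smale, and then $\Sigma$ is convex with $\partial \Sigma$ in the negative region $\Sigma_-$. By \cite[Lemma 1.1]{BE} and the Poincar\'e--Hopf theorem,
\begin{equation}\label{eq:defect}
r\, sl_\Q(L,[\Sigma])+\chi(\Sigma)=2\chi(\Sigma_-).
\end{equation}
A ribbon is convex with $\Sigma_-$ a collar of the boundary. Conversely, by Giroux flexibility, a convex surface with this dividing set is isotopic rel boundary to a ribbon. For $r=1$, the equivalence between bounding a ribbon and being a strongly quasipositive transverse link is \cite[Lemma 3.1 and Propositions 3.2, 3.3]{Ha}.

We use the following standard facts for $r=1$. A \dfn{product disk} in a manifold with convex boundary is a properly embedded disk whose boundary crosses the dividing set twice. The \dfn{exterior} of a Legendrian knot is the complement of a standard neighborhood.

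\begin{enumerate}
\item[(R1)] Every Legendrian graph is the spine of a ribbon. Suppose a Legendrian arc meets $\Sigma$ only in its endpoints, where it continues leaves of the characteristic foliation. Then one can attach to $\Sigma$ a thin \dfn{positive band} containing the arc, whose only singularity is a positive hyperbolic point. This preserves sharpness and the property of being a ribbon. Any arc with ends on $\partial \Sigma$ can be approximated by such a Legendrian arc.
\item[(R2)] Cutting a ribbon along disjoint properly embedded arcs, and possibly discarding components, gives a surface isotopic to a ribbon. Indeed, by flexibility the arcs may be taken to be unstable manifolds of hyperbolic points.
\item[(R3)] A ribbon $\Sigma$ has a \dfn{standard neighborhood}. This is a union of tight handlebodies with convex boundary and dividing set $\partial\Sigma$, which product disks cut into standard balls. Every such handlebody arises in this way. Two contact structures having $\Sigma$ as a ribbon agree on a standard neighborhood after an isotopy.
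\item[(R4)] If $\Sigma$ is a ribbon with connected boundary $T$, a slight enlargement of $\Sigma$ is convex with dividing set $T$. Legendrian realize a curve that runs close to $T$ and crosses it twice. The resulting knot $L_T$ bounds a convex surface whose dividing set is one arc, cutting off a negative half-disk. Cutting the exterior of $L_T$ along this surface gives the complement of a standard neighborhood of $\Sigma$. The construction is supported in an arbitrarily small neighborhood of $T$, so one choice serves for all contact structures that agree near $T$ and have $\Sigma$ as a ribbon.
\end{enumerate}

Call a Seifert surface \dfn{taut} if it maximizes $\chi$ among the homologous surfaces with the same boundary and no sphere components. In a tight manifold sharp surfaces are taut, by the inequalities of \cite{El}. Taut surfaces are incompressible, and hence $\pi_1$--injective, in the link exterior.

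\subsection{Contact invariants}
We use $\Z/2$ coefficients. A contact manifold $(Y,\xi)$ with convex boundary has an invariant $\EH(Y,\xi)\in \SFH(-Y)$ \cite{HKM1}. It is unchanged by isotopies of $\xi$ rel boundary (see \cite{JTZ} for naturality), and it lies in the summand given by the relative $\Spinc$ structure of $\xi$. For the complement of a Darboux ball in $M$ it is the class $c(\xi)$ of \cite{OS}, which is zero if $\xi$ is overtwisted and nonzero if $\xi$ is Stein fillable. We need three results from \cite{HKM2}.

\begin{enumerate}
\item[(C1)] Let $Y'\subset \Int Y$ have convex boundary. If $\EH(Y,\xi)\neq0$ then $\EH(Y',\xi)\neq 0$. If each component of $Y-Y'$ meets $\partial Y$, then $\xi|_{Y-Y'}$ induces a linear map $\SFH(-Y')\to\SFH(-Y)$ that sends the invariant of any contact structure on $Y'$ to the invariant of its extension \cite[Theorem 1.1, Corollary 1.2]{HKM2}.
\item[(C2)] This map is injective if $Y'$ is obtained by cutting $Y$ along a convex surface with Legendrian boundary whose dividing curves are arcs cutting off disjoint half-disks. See the discussion after \cite[Theorem 1.3]{HKM2}, and \cite[Section 6]{HKM1}.
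\item[(C3)] An $S^1$--invariant contact structure on $S^1\times F$ with convex boundary has nonzero invariant if every component of the complement of its dividing set in $F$ meets $\partial F$ \cite[Theorem 1.5]{HKM2}.
\end{enumerate}

\subsection{Pleats}\label{sec:pleats}
The \dfn{dividing set} of an $S^1$--invariant contact structure on a circle bundle is the set of points in the base whose fibers are Legendrian. Every nonempty multicurve that separates the base into positive and negative regions occurs, and it determines the structure up to isotopy. The same is true relative to the boundary \cite{Lu, Gi01}.

Let $Q$ be a square, $s$ its horizontal midline, and $Q^\pm$ its upper and lower halves. A \dfn{pleat} in $(M,\xi)$ is a solid torus $N=S^1\times Q$ on which $\xi$ is invariant, with dividing set three vertical chords. We round corners so that $\partial N$ is convex. An example is
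\begin{equation}\label{eq:model}
\ker(\cos x\, dt+\sin x\, d\theta),\qquad \theta\in S^1,\quad -\epsilon\leq x\leq 2\pi+\epsilon,\quad |t|\leq\delta,
\end{equation}
with chords $x=0,\pi,2\pi$. Put $A=S^1\times s$. The pleat is \dfn{along} $\Sigma$ if $\Sigma\cap N=A$ and $A$ lies in the interior of $\Sigma$.

A \dfn{flattening} of the pleat is a contact structure that equals $\xi$ outside $N$ and near $\partial N$, and is invariant on $N$ with dividing set three chords that meet $s$ in a single point. Each half $Q^\pm$ then contains two arcs, and there are two ways to draw them. So there are four flattenings. We take them to agree near $A$, which is a ribbon for each of them.

The relative Euler class of an invariant structure evaluates on a section as the Euler characteristic of the positive region minus that of the negative region. On each of $Q^\pm$ this is $1$ or $-1$, according to the choice made there. A flattening is \dfn{balanced} if the two values are opposite. The two balanced flattenings are those whose dividing sets again consist of three parallel chords.

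\begin{lemma}\label{lem:relation}
Flattening a pleat along $\Sigma$ does not change $sl_\Q(L,[\Sigma])$. The balanced flattenings $\xi_1,\xi_2$ of any pleat $N$ induce the same $\Spinc$ structure as $\xi$, and $c(\xi)=c(\xi_1)+c(\xi_2)$. Moreover
\[
\EH(Y,\xi)=\EH(Y,\xi_1)+\EH(Y,\xi_2)
\]
for any connected $Y\subset M$ with convex boundary that contains $N$ in its interior.
\end{lemma}
\begin{proof}
For an invariant structure, a nowhere zero invariant section of the contact planes along $\partial A$ extends to such a section over $A$. So $A$ contributes nothing to the relative Euler number that computes $sl_\Q$, before or after flattening. The relative Euler classes of $\xi,\xi_1,\xi_2$ on $N$ are zero and $H^2(N,\partial N)$ has no torsion, so their $\Spinc$ structures agree. The three diagrams of three parallel chords have invariants that add to zero in $\SFH(-N)$, see \cite[Section 7]{HKM2} and \cite{Mat}. Now apply (C1).
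\end{proof}

\subsection{Knotted bands}
A band in a Seifert surface $\Sigma$ is \dfn{tied in} the knot $J$ if there is a ball that meets $\Sigma$ only in this band, and the core of the band is a knotted arc of type $J$ in the ball. Removing a tube around the band from the ball leaves a copy $E_J$ of the exterior of $J$. We fix a meridian disk $D$ of the tube that meets $\Sigma$ in one arc. Its boundary is a meridian of $J$ on $\partial E_J$.

\begin{lemma}\label{lem:band}
Let $\Sigma$ be a taut Seifert surface for a knot $T$, where $M$ and the exterior of $T$ are irreducible. Suppose several nonseparating bands of $\Sigma$ are tied in hyperbolic knots, in disjoint balls. Then each torus $\partial E_J$ is incompressible in $M-T$, and any taut Seifert surface $S$ for $T$ can be isotoped off all the $E_J$. If the interior of $S$ is disjoint from $\Sigma$, the isotopy can be chosen to preserve this.
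\end{lemma}
\begin{proof}
A compressing disk for $\partial E_J$ would lie outside $E_J$. Its boundary would be parallel to $\partial D$, the only slope that is null-homotopic in $M-\Int E_J$. Since $\Sigma$ is incompressible we could take the disk to miss $\Sigma$. Together with $D$ it would form a singular sphere that meets a closed curve on $\Sigma$ algebraically once. This is impossible because $\pi_2(M)=0$.

Thus we may isotope $S$ so that it meets the tori in curves that are essential in both surfaces. The class of $S\cap\partial E_J$ is a multiple of the longitude of $J$. It is zero, because $S\cdot\partial D=\pm T\cdot D=0$. So we can replace $S\cap E_J$ by disjoint boundary-parallel annuli and obtain an oriented surface. This surface has no sphere components, and it is homologous to $S$ since $H_2(E_J)=0$. Tautness gives $\chi(S\cap E_J)\geq0$. Hence $S\cap E_J$ consists of incompressible annuli. As $J$ is hyperbolic they are boundary-parallel, and we push them out. If $S$ misses $\Sigma$, then all these isotopies are across balls and solid tori that miss $\Sigma$.
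\end{proof}

\section{Sharp surfaces}\label{sec:sharp}

The fold and the removal of annuli in the next proof are due to Iida and Suzuki \cite{IS}.

\begin{thm}\label{thm:sharp}
Let $\Sigma$ be a rational Seifert surface for a transverse link $L$ in $(M,\xi)$, and suppose $\xi$ is tight on $M-L$. Then $\Sigma$ is sharp if and only if it can be turned into a ribbon by finitely many isotopies rel $L$ and flattenings of pleats along $\Sigma$. When $\Sigma$ is sharp, any of the four flattenings may be used at each step.
\end{thm}
\begin{proof}
Ribbons are sharp, so Lemma~\ref{lem:relation} gives one implication. Suppose then that $\Sigma$ is sharp and convex.

No component of $\Sigma_-$ is a disk. Otherwise the adjacent positive component would have a second dividing curve in its boundary, because $\Sigma$ has no closed components, and Legendrian realization would give an overtwisted disk in $M-L$. By Equation~\eqref{eq:defect}, $\Sigma_-$ consists of annuli. By Stokes' theorem none of them is a whole component of $\Sigma$. So each is a collar of a boundary component or an \dfn{interior annulus}, bounded by two dividing curves.

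Legendrian realization also shows that no positive disk is adjacent to an interior annulus. Hence a positive component with connected boundary that is adjacent to an interior annulus has positive genus. Fold $\Sigma$ along a nonseparating curve in each such component \cite[Section 5.3]{Ho}. This isotopy creates new interior annuli, and afterwards we have:
\begin{itemize}
\item[$(*)$] each positive component adjacent to an interior annulus has at least two boundary circles.
\end{itemize}

We now remove the interior annuli one at a time, and tightness is no longer needed. If some interior annulus is adjacent to two different positive components, call it $A_0$. Otherwise let $A_0$ be any interior annulus. In the second case each component of $\Sigma$ contains only one positive component, so the one adjacent to $A_0$ has a further boundary circle on a collar. In both cases the core of $A_0$, together with a parallel curve in $\Sigma_+$ on each side of $A_0$, is a nonisolating collection.

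By flexibility we may therefore isotope $\Sigma$ so that, in an invariant neighborhood $\Sigma\times[-\delta,\delta]$, the contact structure is given by \eqref{eq:model} over an annulus $A\supset A_0$. Here $A_0=\{\pi/2\leq x\leq 3\pi/2\}$. This is a pleat along $\Sigma$. Take its flattenings to be
\[
\ker(\cos g(x)\, dt+\sin g(x)\, d\theta)
\]
near $A$, where $g\colon[-\epsilon,2\pi+\epsilon]\to[-\epsilon,\epsilon]$ is a diffeomorphism equal to $x$ near the left end and to $x-2\pi$ near the right end. For each flattening $\Sigma$ is still convex, and its dividing set has lost exactly $\partial A_0$.

Condition $(*)$ persists. In the first case two positive components with at least two boundary circles each have merged into one with at least two. In the second case the positive component has two boundary circles for each remaining interior annulus adjacent to it. By induction we reach a surface whose negative region is a collar of the boundary, and this surface is isotopic to a ribbon.
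\end{proof}

\section{Transverse knots that do not bound ribbons}\label{sec:transverse}

\begin{thm}\label{thm:transverse}
Every closed tight contact $3$--manifold contains transverse knots, in infinitely many smooth knot types, that have a sharp Seifert surface of genus one and are not strongly quasipositive.
\end{thm}

We first show that certain pleats cannot be removed by an isotopy. We then build a genus one surface in $S^3$ with such a pleat, and check that its boundary has no other genus one Seifert surface.

\subsection{An obstruction}

\begin{lemma}\label{lem:obstruction}
Let $\Sigma$ be a Seifert surface for a transverse knot $T$ in $(M,\xi)$. Let $N$ be a pleat along $\Sigma$ whose balanced flattenings $\xi_1,\xi_2$ have $\Sigma$ as a ribbon. Let $X$ be the complement of a standard neighborhood of this ribbon, and let $\gamma^\pm\subset X$ be fibers over points of $Q^\pm$. Suppose that
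\begin{enumerate}
\item $x_1=\EH(X,\xi_1)$ and $x_2=\EH(X,\xi_2)$ are both nonzero, and
\item $[\gamma^+]-[\gamma^-]$ has infinite order in $H_1(X)$.
\end{enumerate}
Then $\Sigma$ is not isotopic, through Seifert surfaces for $T$, to a ribbon for $\xi$.
\end{lemma}
\begin{proof}
Suppose $\Sigma_\tau$, $\tau\in[0,1]$, is such an isotopy. We first make it constant near $T$. Take coordinates about $T$ in which $\xi=\ker(dz+\rho^2 d\phi)$. For $\rho\leq\epsilon$, with $\epsilon$ small, each $\Sigma_\tau$ is a graph $\phi=\phi_\tau(z,\rho)$ on which the circles $\rho=\text{const}$ are positively transverse. Replace $\phi_\tau$ by $\phi_{\tau\kappa(\rho)}$, where $\kappa$ is $0$ near $0$ and $1$ near $\epsilon$. These circles remain positively transverse. So the characteristic foliation of the new $\Sigma_1$ is a product on the collar $\rho\leq\epsilon$ and is unchanged elsewhere, and $\Sigma_1$ is still a ribbon. By isotopy extension there is a contact structure $\zeta$, isotopic to $\xi$ rel a neighborhood of $T$, for which $\Sigma$ itself is a ribbon.

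Carry out (R4) inside this neighborhood, and let $E$ be the exterior of $L_T$. For each of $\xi_1,\xi_2,\zeta$ we get the same convex surface in $E$, with the same dividing set. After isotoping $\zeta$ rel $\partial E$, the three structures agree near this surface. So (C2) provides a single injective map $\Phi\colon \SFH(-X)\to\SFH(-E)$ that applies to all three. Put $y=\EH(X,\zeta)$. By Lemma~\ref{lem:relation},
\[
\Phi(y)=\EH(E,\zeta)=\EH(E,\xi)=\EH(E,\xi_1)+\EH(E,\xi_2)=\Phi(x_1+x_2).
\]
Hence $y=x_1+x_2$.

The structures $\xi_1$ and $\xi_2$ differ only inside the solid tori $S^1\times Q^\pm$. Their relative Euler numbers on $(Q^+,Q^-)$ are $(1,-1)$ and $(-1,1)$, in some order. So the difference of their relative Euler classes on $X$ is Poincar\'e dual to $\pm2([\gamma^+]-[\gamma^-])$, which is not zero. Thus $x_1$ and $x_2$ are nonzero elements of different $\Spinc$ summands. But $y$ lies in a single summand, a contradiction.
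\end{proof}

\subsection{The examples}\label{sec:examples}
Let $\pi\colon S^3\to S^2$ be the circle bundle given by the action $(z_1,z_2)\mapsto(e^{i\theta}z_1,e^{-i\theta}z_2)$. The structure $\xi_\std$ is invariant, with dividing set one circle. So every invariant contact structure on this bundle with connected dividing set is isotopic to $\xi_\std$.

We start instead from an invariant structure $\eta$ whose dividing set consists of three circles of latitude $c_-,c_0,c_+$, in this order. It is overtwisted. Let $q$ be an arc that crosses each circle once, and set
\[
o=q\cap c_0,\qquad \gamma=\pi^{-1}(o),\qquad \A=\pi^{-1}(q).
\]
Fix a hyperbolic strongly quasipositive knot $J$.

\begin{lemma}\label{lem:K}
For a suitable choice of $\eta$ there is a Legendrian knot $K$ in $(S^3,\eta)$ such that
\begin{enumerate}
\item $K$ meets $\A$ transversely in a single point, which lies on $\gamma$,
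\item some ball disjoint from $\A$ meets $K$ in a knotted arc of type $J$, and
\item the exterior of $K$ has nonzero contact invariant.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d\subset S^2$ be a thin disk around the half of $q$ that starts at $o$ and crosses $c_+$. Choose it so that $\partial d$ meets $q$ only at $o$, transversely, and crosses each of $c_0$ and $c_+$ twice. Sections of $\pi$ near $d$ are convex. So by Legendrian realization we may choose $\eta$ so that $\partial d$ has a closed Legendrian lift $K_0$. It bounds a section $D_0$ over $d$, which is a convex disk with two dividing arcs. Therefore $K_0$ is an unknot with $\tb=-2$ in a tight ball around $D_0$. By \cite{EF} it is a single stabilization of the standard Legendrian unknot, and reversing its orientation reverses the sign of the stabilization. Note that $K_0$ satisfies (1).

Let $\Lambda_\pm$ be Legendrian fibers over points of $c_\pm$ outside $q\cup d$. The complement of small invariant neighborhoods of $\Lambda_+$ and $\Lambda_-$ is $S^1$ times an annulus. Its dividing set consists of the core $c_0$ and one boundary-parallel arc at each end. By (C3), its contact invariant is nonzero.

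The complement of $\A\cup D_0$ is connected. In it, take ribbons of $\Lambda_+$ and of $\Lambda_-$, and a ribbon with boundary $J$ in a small Darboux ball. Join the first two by positive bands to get a surface with connected boundary, and attach the third by one more positive band. This gives a ribbon $R$ with connected boundary, which contains $\Lambda_\pm$ in its interior and misses $\A\cup D_0$. Let $L_{\partial R}$ be the Legendrian knot from (R4). It misses $\A$ and satisfies (2).

Let $K$ be the Legendrian connected sum of $L_{\partial R}$ and $K_0$, taken along an arc that avoids $\A$, the interior of $D_0$, and the ball in (2). Then $K$ satisfies (1) and (2). It is Legendrian isotopic to a stabilization of $L_{\partial R}$, whose sign we can choose by orienting $K_0$. A stabilization adds to a convex Seifert surface one dividing arc that cuts off a half-disk \cite{EH}, and we choose the sign for which this half-disk is negative.

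The stabilized knot then bounds a convex surface that contains $\Lambda_\pm$ and whose dividing set consists of two arcs cutting off disjoint half-disks. Cut the exterior of the knot along this surface. The result lies in the complement of $\Lambda_+\cup\Lambda_-$, so it has nonzero invariant by (C1). Now (3) follows from (C2).
\end{proof}

Let $Q$ be a disk neighborhood of $q$, so thin that $K$ meets $N=\pi^{-1}(Q)$ in a single arc. This arc projects to an arc $s\subset Q$ that crosses $q$ and $c_0$ at $o$ and misses $c_\pm$. Write $l_i$ and $r_i$ for the ends of the chord $c_i\cap Q$ on the two sides of $q$. Name the sides so that $s$ separates $l_0,l_+,r_+$ from $l_-,r_-,r_0$. The three diagrams of parallel chords with these ends are
\[
\Gamma=\{l_0l_-,\ l_+r_-,\ r_+r_0\},\quad
\Gamma_1=\{l_0l_+,\ l_-r_+,\ r_-r_0\},\quad
\Gamma_2=\{l_-r_-,\ l_0r_0,\ l_+r_+\}.
\]
Let $\xi,\xi_1,\xi_2$ be invariant contact structures that equal $\eta$ outside $N$ and near $\partial N$ and have these dividing sets in $Q$. We take $\xi_2=\eta$, and we take $\xi_1$ to agree with $\eta$ near $\pi^{-1}(s)$. Every chord of $\Gamma$ crosses $s$. So $N$ is a pleat for $\xi$, and $\xi_1,\xi_2$ are its balanced flattenings.

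Outside $Q$ the dividing set joins $l_i$ to $r_i$ for each $i$. It follows that $\Gamma$ and $\Gamma_1$ each close up to a single circle. Hence \emph{both $\xi$ and $\xi_1$ are isotopic to $\xi_\std$}.

Let $A$ be the annulus $\pi^{-1}(s)$, extended slightly beyond $N$ along $\pi(K)$. It is a Hopf band, and it is a ribbon for $\eta$. Attach a positive band along the rest of $K$. The result $\Sigma$ is a once-punctured torus that contains $\gamma\cup K$, and its band is tied in $J$. It is a ribbon for $\xi_1$ and $\xi_2$. By Lemma~\ref{lem:relation} it is sharp for $\xi$, so $T=\partial\Sigma$ is a transverse knot in $(S^3,\xi)$ with $sl(T)=1$.

\begin{lemma}\label{lem:unique}
Every genus one Seifert surface for $T$ is isotopic to $\Sigma$.
\end{lemma}
\begin{proof}
Any two minimal genus Seifert surfaces for a knot in $S^3$ are joined by a sequence of such surfaces in which consecutive terms have disjoint interiors \cite{ST}. So it is enough to consider a genus one surface $S$ whose interior misses $\Sigma$. By Lemma~\ref{lem:band} we may assume $S$ misses $E_J$.

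Then $S\cap D$ consists of circles and one arc $\sigma'$, which has the same ends as $\sigma=\Sigma\cap D$. The two arcs bound a disk $\Delta\subset D$. Since $S$ is incompressible we can remove the circles inside $\Delta$. Now $\Delta$ lies in one of the two regions bounded by $S\cup\Sigma$. Call this region $P$.

Cut $P$ along $\Delta$. The result $P_0$ is bounded by $\Sigma_0\cup S_0$, where $\Sigma_0$ and $S_0$ are obtained by cutting $\Sigma$ and $S$ along $\sigma$ and $\sigma'$. The surface $\Sigma_0$ is isotopic to the Hopf band $A$. The surface $S_0$ has the same boundary and $\chi(S_0)=0$. It is connected, since the Hopf link has nonzero linking number, so it is an annulus. As $\Sigma_0$ is a fiber, both regions bounded by $\Sigma_0\cup S_0$ are products. In particular $P_0$ is a product. Regluing along $\Delta$ shows that $P$ is a product between $\Sigma$ and $S$.
\end{proof}

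\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
We first show that $T$ bounds no ribbon in $(S^3,\xi)$. Such a ribbon would have Euler characteristic $-sl(T)=-1$, so it would be isotopic to $\Sigma$ by Lemma~\ref{lem:unique}. It therefore suffices to check the hypotheses of Lemma~\ref{lem:obstruction}.

We have $x_1\neq0$ by (C1), since $c(\xi_1)\neq0$. As $K$ lies in the interior of $\Sigma$, the manifold $X$ lies in the exterior of $K$. So $x_2\neq0$ by (C1) and Lemma~\ref{lem:K}. Finally, $\gamma^\pm$ are the two push-offs of $\gamma$ from $\Sigma$, and $K$ crosses $\gamma$ once on $\Sigma$. Thus linking with $K$ is a homomorphism $H_1(X)\to\Z$ that takes $[\gamma^+]-[\gamma^-]$ to $\pm1$. This proves that $T$ bounds no ribbon.

By Lemma~\ref{lem:band}, $E_J$ is a piece of the JSJ decomposition of the exterior of $T$. Letting $J$ run through the hyperbolic strongly quasipositive twist knots gives infinitely many knot types.

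Now let $M$ be any closed tight contact manifold, and place $\Sigma$ in a Darboux ball of $M$. Suppose $T$ bounds a ribbon $R$ in $M$, in any relative homology class. We argue as in \cite{Co}. Consider submanifolds $P\subset M$ that contain $T$ in their interior, have convex boundary, and are diffeomorphic to $S^3$ minus finitely many open balls. Capping $P$ with standard balls gives $(S^3,\xi_\std)$ by \cite{El, Co}, and hence a transverse knot $T_P$ in it. If $P\subset \Int P'$, then the complement of $P$ in the capped $P'$ consists of tight balls. These are standard \cite{El}, so $T_P$ and $T_{P'}$ are contactomorphic.

Begin with $P$ the Darboux ball, with $\partial P$ transverse to $R$. Suppose $\partial P$ meets $R$. Since $R$ is incompressible, some circle of intersection bounds a disk in $R$, and we take an innermost such disk. If it lies in $P$, cut $P$ along it and keep the piece containing $T$. If it lies outside $P$, add a neighborhood of it to $P$. After a small perturbation the new submanifold is of the same kind, is nested with the old one, and has boundary meeting $R$ in fewer circles. Eventually $R\subset P$. Then $T_P$ bounds a ribbon in $(S^3,\xi_\std)$, and so does the original knot $T$. This is a contradiction.
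\end{proof}

The same smooth knot $T$ bounds the ribbon $\Sigma$ in $(S^3,\xi_1)$. So its knot type is strongly quasipositive, as it must be by \cite{IS}, and this knot type is not transversely simple.

\section{Smooth knot types}\label{sec:types}

\begin{thm}\label{thm:types}
For a tight contact structure $\xi$ on a closed irreducible $3$--manifold $M$ the following are equivalent.
\begin{enumerate}
\item Every sharp rational Seifert surface is smoothly isotopic to a ribbon.
\item Every knot type in which the Bennequin bound is attained has a strongly quasipositive representative.
\item Every pleat has a flattening that is isotopic to $\xi$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (3), and let $\Sigma$ be sharp. Apply Theorem~\ref{thm:sharp}, using at each step a flattening isotopic to $\xi$. Then $\Sigma$ is a ribbon for a contact structure isotopic to $\xi$, which gives (1). Clearly (1) implies (2).

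Suppose (3) fails. Then $M\neq S^3$, because by Lemma~\ref{lem:relation} every pleat in the tight $S^3$ has a tight flattening. So $\pi_1(M)\neq1$. Lemma~\ref{lem:surface} below gives a sharp Seifert surface that is not isotopic to a ribbon. Add positive bands until its boundary is connected and it contains a loop that is essential in $M$. By (R2) the new surface is still not isotopic to a ribbon. Lemma~\ref{lem:rigid} then shows that (2) fails.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $N$ be a pleat in a tight contact manifold $(M,\xi)$. There is a sharp Seifert surface $\Sigma$ such that every tight contact structure having $\Sigma$ as a ribbon is isotopic to a flattening of $N$. In particular, if no flattening is isotopic to $\xi$, then $\Sigma$ is not smoothly isotopic to a ribbon for $\xi$.
\end{lemma}
\begin{proof}
We may assume that $\partial A$ consists of two of the six dividing curves of $\partial N$. Let $s'\subset \Int s$ be a subarc that crosses all three chords, and put $A'=S^1\times s'$. Choose the flattenings to agree with $\xi$ near the two annuli $A-\Int A'$. In each of these annuli choose a leaf of the characteristic foliation, running from $\partial A'$ to $\partial N$. Call these Legendrian arcs $a_1$ and $a_2$.

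By \cite[Theorem 1.1]{HKM1}, we can write $M-\Int N=\nu(G)\cup H$. Here $\nu(G)$ is a standard neighborhood of a Legendrian graph whose endpoints lie on the dividing set of $\partial N$, and $H$ is a union of handlebodies that product disks cut into standard balls. We may assume the $a_i$ miss $\nu(G)$. By (R3), $H$ is the standard neighborhood of a ribbon $R$, and the $a_i$ end on the dividing set $\partial R$ of $\partial H$.

Let $\Sigma$ be the union of $A'$, $R$, and positive bands along $a_1$ and $a_2$. It is sharp for $\xi$, and it is a ribbon for the four flattenings. Its standard neighborhood $U$ for these flattenings is the union of $H$ and neighborhoods of $A'$, $a_1$ and $a_2$. The complement of $U$ consists of $\nu(G)$ and the remainder of $N$.

Each annulus of $A-\Int A'$ joins a dividing curve on the neighborhood of $A'$ to a dividing curve on $\partial N$. Once $a_i$ is drilled out, it becomes a product disk, up to a small isotopy. These two disks, the disks in which $\nu(G)$ meets $N$, and the meridian disks of $\nu(G)$ are all product disks for $M-\Int U$. They cut it into balls and two solid tori $N^\pm$, which are slightly shrunken copies of $S^1\times Q^\pm$. Each of these solid tori has four longitudinal dividing curves.

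Let $\zeta$ be a tight contact structure having $\Sigma$ as a ribbon. By (R3) we may isotope $\zeta$ to agree with the flattenings on $U$. A convex product disk in a tight manifold has a single dividing arc, and tight structures on a ball are unique \cite{El}. So we may further isotope $\zeta$ to agree with the flattenings everywhere outside $N^+\cup N^-$. A tight structure on $N^\pm$ is determined by the dividing set of a convex meridian disk with two dividing arcs. There are two possibilities on each solid torus, and the four combinations are the four flattenings.
\end{proof}

A knot can have many Seifert surfaces, and the boundary of the surface just constructed might bound some other ribbon. The next lemma removes this difficulty.

\begin{lemma}\label{lem:rigid}
Let $(M,\xi)$ be tight and $M$ irreducible. Let $\Sigma$ be a sharp Seifert surface for a knot $T$, containing a loop that is essential in $M$. There is a sharp Seifert surface $\widehat\Sigma$ with connected boundary such that, if the knot type of $\partial\widehat\Sigma$ has a strongly quasipositive representative, then $\Sigma$ is smoothly isotopic to a ribbon.
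\end{lemma}
\begin{proof}
The knot $T$ does not lie in a ball. Otherwise the boundary of the ball would meet the incompressible surface $\Sigma$ in inessential circles, and every loop on $\Sigma$ would be null-homotopic in $M$. So the exterior $E$ of $T$ is irreducible. The same argument will apply to $\partial\widehat\Sigma$.

Let $X$ be $E$ cut along $\Sigma$, and let $g_1,\ldots,g_m$ generate $\pi_1(X)$, based at a point of $\partial E$. Choose a Legendrian link $\Lambda\subset X$ whose components represent the conjugacy classes of all the $g_i$ and $g_ig_j$, and give each component a hyperbolic local knot. Take the ribbon annuli of the components of $\Lambda$. Attach each annulus to $\Sigma$ by two positive \dfn{joining bands}, one at each of its boundary circles, and tie these bands in hyperbolic knots too. The result $\widehat\Sigma$ is sharp and has connected boundary. All its knotted bands are nonseparating.

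Suppose $\partial\widehat\Sigma$ has a Seifert surface $S$, in any relative homology class, that is smoothly isotopic to a ribbon. Then $S$ is taut. By Lemma~\ref{lem:band} we may assume that $S$ misses the boundary of the disk $D$ of each knotted band. So $S\cap D$ contains an arc joining the two points of $\partial\widehat\Sigma\cap D$. After an isotopy near $D$, the surfaces $S$ and $\widehat\Sigma$ coincide near this arc.

Cut both surfaces along all these arcs. Then $\widehat\Sigma$ becomes a copy of $\Sigma$ together with one disk for each component of $\Lambda$. By (R2), $S$ becomes a surface $S'$ with the same boundary that is isotopic to a ribbon, and so is $\pi_1$--injective. The boundary of each of the disks bounds a disk missing the rest of $\partial S'$. Its push-off into $S'$ is therefore the zero-framed longitude, which is null-homotopic in the link exterior. So it bounds a disk component of $S'$.

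It follows that if we cut $S$ along the joining bands only, we get a surface $S_0$ together with annuli whose boundaries are parallel to the components of $\Lambda$. After an ambient isotopy that retracts the cut bands, $S_0$ is a Seifert surface for $T$. It is isotopic to a ribbon by (R2), and it is disjoint from a link homotopic to $\Lambda$ in $E$. It remains to show that $S_0$ is isotopic to $\Sigma$.

The group $\pi_1(E)$ acts on the tree dual to the lifts of $S_0$ in the universal cover of $E$. Each $g_i$ and each $g_ig_j$ fixes a vertex. So $\pi_1(X)$ fixes a vertex $v$, by \cite[I.6.5]{Se}. The two push-offs of $\Sigma$ lie in $X$, and their fundamental groups are conjugate by the meridian $\mu$ of $T$. Hence, for one orientation of $\mu$, the group $\pi_1(\Sigma)$ fixes both $v$ and $\mu v$.

The meridian acts as a translation of length one. The edges of its axis are the lifts of $S_0$ that meet the lift of $\partial E$ through the base point. The segment from $v$ to $\mu v$ contains one of these edges, so $\pi_1(\Sigma)$ fixes that edge. This means that, after sliding $\partial S_0$ along $\partial E$, we have $\partial S_0=\partial\Sigma$ and $\pi_1(\Sigma)\subset\pi_1(S_0)$ with base point on the common boundary.

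Since $E$ is aspherical, $\Sigma$ is homotopic rel boundary into $S_0$. The resulting map $\Sigma\to S_0$ is $\pi_1$--injective and is the identity on the boundary, so it is homotopic rel boundary to a homeomorphism \cite[Lemma 1.4.3]{Wa}. Incompressible surfaces in an irreducible manifold that are homotopic rel boundary are isotopic \cite[Corollary 5.5]{Wa}. Thus $\Sigma$ is isotopic to $S_0$.
\end{proof}

\begin{cor}\label{cor:examples}
The conditions of Theorem~\ref{thm:types} hold for all tight contact structures on lens spaces and on small Seifert fibered $L$--spaces. They fail for the Stein fillable contact structure on $T^3$.
\end{cor}
\begin{proof}
On a lens space \cite{Gi00, Ho} or a small Seifert fibered $L$--space \cite{Mk}, tight contact structures have nonzero contact class and are determined up to isotopy by their $\Spinc$ structures. By Lemma~\ref{lem:relation}, one of the balanced flattenings of any pleat has nonzero contact class, and it has the same $\Spinc$ structure as $\xi$. So it is isotopic to $\xi$.

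Now let $\xi=\ker(\cos z\,dx+\sin z\,dy)$ on $T^3=\R^3/(\Z\times\Z\times2\pi\Z)$. It is invariant under the circle action in the $x$--direction, with dividing set $\{\cos z=0\}$ in the $(y,z)$--torus. A linear curve $k$ in the class $(1,2)$ crosses the dividing set four times. Let $s\subset k$ be an arc containing three of the crossings. Over a thin neighborhood of $s$ we get a pleat.

The dividing set of each of its four flattenings meets $k$ only twice. Apply Legendrian realization on the convex torus $\{x=0\}$. It shows that each flattening contains a Legendrian curve isotopic to $k$ with twisting $-1$ relative to the linear framing. Kanda \cite{Ka} showed that in $(T^3,\xi)$, a Legendrian curve isotopic to a linear curve that winds $n$ times in the $z$--direction has twisting at most $-|n|$. Here $n=2$, so no flattening is isotopic to $\xi$.
\end{proof}

\end{document}
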